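\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Whit}{Whit}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\gen}{\text{-}\mathrm{gen}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

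\title{Irregular types in categorical Moy-Prasad theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We attach to every category $C$ with an action of the loop group $G((t))$ a set of irregular types, refining its depth. We prove that $C$ has nonzero invariants under a Moy-Prasad subgroup $K$ exactly when one of these types is realized in the annihilator of $\Lie K$. This strengthens the generation theorem of Yang \cite{Y1}, and it determines all universal containments among the subcategories generated by Moy-Prasad invariants. In particular, for every $r\geq 0$, the depth $\leq r$ part of $C$ is generated by the invariants of the single subgroup $K_{r\check\rho,r+}$, so categories of depth at most $r$ are the modules over one Hecke category. We also show that a category with a regular irregular type has a nonzero Whittaker model.
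\end{abstract}

\tableofcontents

\section{Introduction}

The local geometric Langlands conjecture relates categories acted on by a loop group $G((t))$ to connections on the punctured disk for the dual group. Such a connection has an irregular type, namely the polar part of its canonical form over a ramified cover. The order of the pole is its slope. Both invariants should be visible on the side of $G((t))$-categories.

For the slope, this was carried out by Yang \cite{Y1}, following Moy-Prasad \cite{MP} and Chen-Kamgarpour \cite{CK}. The depth $\leq r$ part $C_{\leq r}$ of a $G((t))$-category $C$ is generated by the invariants $C^{K_{x,r+}}$ under the Moy-Prasad subgroups, for all points $x$ of an apartment. Yang's main theorem identifies the part of $C^{K_{x,r+}}$ of depth less than $r$ with the part supported on unstable characters of $K_{x,r}/K_{x,r+}$. It follows that a nonzero category purely of depth $r>0$ contains a semistable character at \emph{some} point $x$.

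This does not say which points $x$ work, and so it does not decide whether a given $C^{K_{x,r+}}$ vanishes. For $r=0$, Raskin and Yang \cite[Section 2.4]{RY} proved that the pro-unipotent radical of the Iwahori subgroup suffices to generate $C_{\leq 0}$. For integral $r$ and the category of Kac-Moody modules at critical level, generation by a congruence subgroup is asserted in \cite[Section 4.5.2]{Y1}. We know of no earlier answer for general $C$ and $r$.

We answer the question for all $C$, $x$ and $r$. An element $\gamma\in\fg((t))$ has an irregular type $\irr(\gamma)$, the polar part of its eigenvalues. We define a set $\Irr(C)$ of irregular types, and we prove in Theorem \ref{main} that
\[
C^K\not\cong 0\quad\Longleftrightarrow\quad \Irr(C)\cap\irr(\fk^{\perp})\neq\emptyset.
\]
Here $K$ is any $K_{x,r+}$, or more generally any open pro-unipotent normal subgroup of an Iwahori subgroup, and $\fk^\perp$ is the annihilator of its Lie algebra. Yang's theorem is recovered by remembering only slopes.

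Two consequences can be stated without mentioning $\Irr(C)$. First, the $K'$-invariants generate the $K$-invariants in every $G((t))$-category if and only if every element of $\fk^\perp$ is conjugate into $\fk'^\perp$ (Corollary \ref{compare}). Second, for every $r\geq 0$ and every $C$,
\[
C_{\leq r}\ \text{ is generated by }\ C^{K_{r\check\rho,r+}}
\]
(Theorem \ref{single}). So the family of generators in \cite{Y1} can be replaced by one explicit generator in each depth. This is special to the categorical setting. For $p$-adic $\mathrm{SL}_2$, no single $K_{x,0+}$ has fixed vectors in all irreducible representations of depth zero.

The closest recent work is \cite{Y2}, which stratifies Moy-Prasad quotients by twisted Levi subgroups. It announces papers, some with Dhillon and Varshavsky, in which every $G((t))$-category will be built by induction from twisted Levi subgroups. The nonemptiness of $\Irr(C)$ should be viewed as a weak form of that announced result, which we do not use. Our main point is the opposite direction: one irregular type forces nonvanishing for \emph{every} subgroup that can see it. For finite-dimensional $G$, a relation between generalized Whittaker models and nilpotent orbits is established in \cite{DF}.

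In Section 2 we define $\Irr(C)$, using Kirillov's orbit method for unipotent groups in the sheaf-theoretic form of Boyarchenko-Drinfeld \cite{BD}. The elements that enter the definition are analogous to the data used for $p$-adic types in \cite{KM,Fi}.

In Section 3 we prove the main theorem. The proof runs the reduction algorithm of Babbitt-Varadarajan \cite{BV} along a path in the building, in a form where each step can be reversed. Following cosets along such paths is an idea of DeBacker \cite{De}. The reversal is a version of the root exchange of \cite{GGS}, which also underlies \cite{Ra1} and \cite[Section 5]{Y1}. The step that fails for $p$-adic groups is Lemma \ref{springer}. It adapts the Springer-theoretic argument of \cite{MV,BGO}.

In Section 4 we deduce the statements on generators. The point $r\check\rho$ comes from the Kostant section, in parallel with the existence of oper structures \cite{FZ} and the formula for their slopes \cite{CK}. We end with applications to Kac-Moody modules and Whittaker models.

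\subsection{Notation}

The field $k$ is algebraically closed of characteristic $0$. The group $G$ is connected reductive over $k$, with Borel subgroup $B=TN$ and Weyl group $W$, and $\check\rho$ is the half-sum of the positive coroots. As in \cite{Y1}, categories are cocomplete dg-categories, functors are continuous, and actions are strong actions in the sense of \cite{Be}. The level is arbitrary, and we omit it from the notation. This is harmless because, apart from translation by single elements, we only use the actions of subgroups of parahoric subgroups. The level splits over these, canonically so in the pro-unipotent case.

A nonzero D-module can have zero fiber at every closed point. We therefore fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. Our $G((t))$-categories are always defined over $k$, but groups and Lie algebras are taken over $\Omega$ and act on the base change. Base change does not affect the vanishing of a category. We put $F=\Omega((t))$. Unless otherwise stated, ``conjugate'' means conjugate under $G(F)$.

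For $x\in X_*(T)\otimes\mathbb{R}$, the \emph{$x$-degree} of $\fg_\alpha t^i$ is $\langle\alpha,x\rangle+i$, where $\fg_0=\mathfrak{t}$. For real $s$, we write $\fk_{x,=s}$, $\fk_{x,s}$ and $\fk_{x,s+}$ for the parts of $\fg((t))$ of degree $=s$, $\geq s$ and $>s$. We use the same subscripts for graded subspaces. For $r\geq0$, the subgroups with Lie algebras $\fk_{x,r}$ and $\fk_{x,r+}$ are $K_{x,r}$ and $K_{x,r+}$. We put $U_x=K_{x,0+}$. Then $K_{x,0}=L_x\ltimes U_x$, where $L_x$ is connected reductive with Lie algebra $\fk_{x,=0}$ and preserves $x$-degrees. We fix a rational point $x_0$ in an open alcove and put $I=K_{x_0,0}$.

A subgroup of $G((t))$ is \emph{open unipotent} if it is conjugate to a closed subgroup of $U_{x_0}$ that contains a congruence subgroup. It is \emph{standard} if it is defined over $k$ and is conjugate to such a subgroup that is moreover normal in $I$. Every $K_{x,r+}$ is standard.

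We fix a nondegenerate invariant symmetric form $(-,-)$ on $\fg$, and pair $X,Y\in\fg((t))$ by the constant term of $(X,Y)$. Then $\fk_{x,r+}^\perp=\fk_{x,-r}$. The continuous dual of the Lie algebra of an open unipotent subgroup $U$ is $\fu^*=\fg((t))/\fu^\perp$.

\section{Definition}

\subsection{Irregular types}

Let $\overline F=\bigcup_n\Omega((t^{1/n}))$. The semisimple part of $\gamma\in\fg((t))$ is $G(\overline F)$-conjugate to an element $\sum_q a_qt^q$ of $\mathfrak{t}\otimes\overline F$, unique up to $W$. The \emph{irregular type} $\irr(\gamma)$ is the $W$-orbit of $\sum_{q<0}a_qt^q$. Its \emph{slope} is the order of the pole, or $0$ if there is no pole. We call $\gamma$ \emph{pure} if it is $G(\overline F)$-conjugate to $\sum_{q<0}a_qt^q$.

Since $\mathfrak{t}\to\mathfrak{t}/W$ is finite, the slope is at most $r$ if and only if, for all $d$, every homogeneous invariant polynomial of degree $d$ has valuation at least $-dr$ on $\gamma$. So an element of $\fk_{x,-r}$ has slope at most $r$. For $r>0$, equality holds exactly when its component of degree $-r$ is not nilpotent.

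\begin{definition}
Let $x$ be rational. An element $\Gamma\in\fg((t))$ is \emph{polar at $x$} if $\Gamma=\Gamma_1+\dots+\Gamma_j$, where $j\geq0$, the $\Gamma_i\in\fk_{x,=-r_i}$ are nonzero commuting semisimple elements, and $r_1>\dots>r_j>0$.
\end{definition}

Given such a $\Gamma$, put $r_\Gamma=r_j$, with $r_\Gamma=\infty$ if $\Gamma=0$. We always write $\fm\subseteq\fg((t))$ for the common centralizer of the $\Gamma_i$, and $H$ for the identity component of their common centralizer in $L_x$. Thus $\fg((t))=\fm\oplus\fm^\perp$ as graded spaces, and $\Lie H=\fm_{x,=0}$. If $\mu\in X_*(T)\otimes\mathbb{Q}$ commutes with the $\Gamma_i$, then $\Gamma$ is also polar at $x+\mu$.

These objects have a finite-dimensional description. Fix an isomorphism $\zeta$ from $\mathbb{Q}/\mathbb{Z}$ to the group of roots of unity. It attaches to a rational point $x$ an element $\theta_x\in T$ of finite order, with $\alpha(\theta_x)=\zeta(\langle\alpha,x\rangle)$. For $v\in\fk_{x,=s}$ we have $\Ad_{t^x}v=\bar vt^s$, where $\bar v\in\fg$ is the value of $v$ at $t=1$. The map $v\mapsto\bar v$ identifies $\fk_{x,=s}$ with the $\zeta(s)$-eigenspace of $\theta_x$, and $L_x$ with $Z_G(\theta_x)^\circ$. The common centralizer $M\subseteq G$ of the $\bar\Gamma_i$ is a Levi subgroup normalized by $\theta_x$, and $H$ is identified with $(M^{\theta_x})^\circ$. We record three consequences.

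\begin{enumerate}
\item[(a)] The Jordan components of an element of $\fm_{x,=s}$ lie in $\fm_{x,=s}$. By the graded Jacobson-Morozov theorem, a nonzero nilpotent $e\in\fm_{x,=s}$ belongs to an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\fm$ with $h$ of degree $0$ and $f$ of degree $-s$. Then $h$ is a cocharacter of $H$. After conjugating all the data by an element of $L_x$, we may assume $h\in X_*(T)$.
\item[(b)] The denominator of each $r_i$ divides a fundamental degree of $G$. Indeed, some fundamental invariant $P$, of degree $d$, is nonzero on $\bar\Gamma_i$, and $P(\bar\Gamma_i)t^{-dr_i}=P(\Gamma_i)\in F$.
\item[(c)] For $X\in\fm_{x,0}$ we have $\irr(\Gamma+X)=\irr(\Gamma)$, and $\Gamma+X$ is pure if and only if $X=0$. Indeed, $\Ad_{t^x}$ takes $\Gamma$ to the central element $\sum\bar\Gamma_it^{-r_i}$ of $\Lie M\otimes\overline F$, and takes $X$ into $(\Lie M)[[t^{1/n}]]$ for some $n$. So the eigenvalues of $X$ involve only nonnegative powers of $t$.
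\end{enumerate}

\begin{lemma}\label{split}
Let $\Gamma$ be polar at $x$, let $Y\in\fg((t))$ have all its components in degrees $>-r_\Gamma$, and let $d>-r_\Gamma$.
\begin{enumerate}
\item For $A\in\fm^\perp_{x,=d}$, there is $g\in U_x$ with $\Ad_g(\Gamma+Y)\in\Gamma+Y+A+\fk_{x,d+}$.
\item If $Y\in\fm+\fk_{x,d}$, then $\Gamma+Y$ is $U_x$-conjugate to $\Gamma+X$, where $X\in\fm$ agrees with the $\fm$-component of $Y$ modulo $\fk_{x,d+}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $\fm^\perp$ is a direct sum of graded subspaces, indexed by $i$, on which $\ad\Gamma_1,\dots,\ad\Gamma_{i-1}$ vanish and $\ad\Gamma_i$ is invertible. For (1) we may assume that $A$ lies in the $i$th one. Write $A=[Z,\Gamma_i]$ with $Z$ in the same subspace, of degree $d+r_i>0$. Then $[Z,\Gamma+Y]\in A+\fk_{x,d+}$, and further brackets with $Z$ raise the degree. So $g=\exp Z$ works.

For (2), use (1) to cancel the $\fm^\perp$-components in each degree $d'\geq d$ in turn. The element used in degree $d'$ lies in $K_{x,d'+r_\Gamma}$, so the product converges.
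\end{proof}

\subsection{Supports for unipotent groups}

Let $C$ be a $G((t))$-category and $U$ an open unipotent subgroup. Let $\cY\subseteq\fu^*$ be a locally closed $U$-stable subvariety of finite type. It lies in $\bar\fu^*$ for some finite-dimensional quotient $\bar U=U/K$. We write $\omega_\cY$ for the $*$-extension of its dualizing complex, and we put
\[
E_\cY=\exp_*\Phi(\omega_\cY)\in D(\bar U).
\]
Here $\Phi$ is the Fourier transform, which takes $!$-tensor products to convolutions \cite{Be}. The object $E_\cY$ acts on $C$ by first averaging to $C^K$, and this action does not depend on $K$. We fix the sign in $\Phi$ so that $E_{\{\psi\}}$ is the projector onto $C^{U,\psi}$ when $\psi$ is a character. By Lemma \ref{convolution},
\begin{equation}\label{idem}
E_\cY*E_{\cY'}\cong E_{\cY\cap\cY'}.
\end{equation}

Recall that orbits of unipotent groups on affine varieties are closed. Let $\Sigma_U(C)$ be the set of $\gamma\in\fu^*$ such that $E_{U\cdot\gamma}$ acts nontrivially on $C$. A character $\psi$ lies in $\Sigma_U(C)$ exactly when $C^{U,\psi}\not\cong0$. Conjugation by $g\in G(F)$ takes $\Sigma_U(C)$ to $\Sigma_{gUg^{-1}}(C)$.

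\begin{lemma}\label{support}
\begin{enumerate}
\item $E_\cY$ acts nontrivially on $C$ if and only if $\cY$ meets $\Sigma_U(C)$.
\item If $U'\subseteq U$ is open unipotent, then $\Sigma_{U'}(C)$ is the image of $\Sigma_U(C)$ under the restriction map $p:\fu^*\to\fu'^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $\cY$ contains an orbit $\cO$, then $E_\cO\cong E_\cO*E_\cY$ by \eqref{idem}. This proves one direction.

For the other, we may assume $U\subseteq U_{x_0}$. Then $U$, $K$ and $\cY$ are defined over an algebraically closed subfield $k'\subseteq\Omega$ of finite transcendence degree over $k$. If $E_\cY$ acts nontrivially, then $E_\cY*c\neq0$ for some $c\in C^K\otimes_kk'$. Push $\omega_{\bar U\times\cY}$ forward along $(u,\gamma)\mapsto(\gamma,u\cdot\gamma)\in\cY\times\bar\fu^*$, and apply $\exp_*\Phi$ in the second variable. Call the result $\mathcal{E}\in D(\cY\times\bar U)$. The group $\bar U$ and its subgroups are affine spaces. So, up to shifts, the $!$-fiber of $\mathcal{E}$ at $\gamma$ is $E_{U\cdot\gamma}$, and its pushforward to $\bar U$ is $E_\cY$. Hence $\mathcal{E}*c$ is a nonzero family of objects over $\cY$. By Lemma \ref{fibers}, its fiber at some $\gamma\in\cY(\Omega)$ is nonzero, and then $\gamma\in\Sigma_U(C)$.

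(2) Every closed subgroup of a unipotent group is subnormal, so we may assume that $U'$ is normal in $U$. Let $\gamma'\in\fu'^*$, and let $\cZ$ be its $U$-orbit. The object $E_{p^{-1}\cZ}$ is the pushforward of $E_\cZ$ from $U'$ to $U$. By (1), $\cZ$ meets $\Sigma_{U'}(C)$ if and only if $p^{-1}\cZ$ meets $\Sigma_U(C)$. Both $\Sigma_{U'}(C)$ and $\Sigma_U(C)$ are $U$-stable, so this says that $\gamma'\in\Sigma_{U'}(C)$ if and only if $\gamma'\in p(\Sigma_U(C))$.
\end{proof}

\subsection{The set $\Irr(C)$}

A \emph{cell} $b=(x,\gamma)$ consists of a rational point $x$ and a coset $\gamma+\fk_{x,0}$, that is, a point of $\fu_x^*$. It \emph{occurs} in $C$ if this point lies in $\Sigma_{U_x}(C)$. We write $[b]$ for the set of conjugates of elements of the coset. A cell is \emph{polar} if it has the form $(x,\Gamma)$ with $\Gamma$ polar at $x$. By Lemma \ref{split} and (c), all elements of such a cell have irregular type $\irr(\Gamma)$. We call this the type of the cell.

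\begin{definition}
$\Irr(C)$ is the set of types of the polar cells that occur in $C$.
\end{definition}

\section{The nonvanishing criterion}

\subsection{Statement of the main theorem}

\begin{theorem}\label{main}
Let $C$ be a $G((t))$-category, $U$ an open unipotent subgroup, and $\psi$ a character of $U$.
\begin{enumerate}
\item If $C^{U,\psi}\not\cong0$, then $\psi+\fu^\perp$ contains an element whose irregular type lies in $\Irr(C)$.
\item If $\psi+\fu^\perp$ contains a pure element whose irregular type lies in $\Irr(C)$, then $C^{U,\psi}\not\cong0$.
\item For a standard subgroup $K$, we have $C^K\not\cong0$ if and only if $\Irr(C)$ meets $\irr(\fk^\perp)$.
\end{enumerate}
\end{theorem}

Every $C$ is generated by its invariants under congruence subgroups. So the theorem implies that $\Irr(C)$ is empty only for $C\cong0$.

\begin{example}
For the trivial action on $\operatorname{Vect}$, the only irregular type is $0$. A nonzero character $\psi$ can be represented by a nilpotent element, and then $\operatorname{Vect}^{U,\psi}\cong0$. So purity cannot be dropped from (2).
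\end{example}

\subsection{Proof of Theorem \ref{main}}

\subsubsection{Outline}

Say that a cell $b$ \emph{reduces to} a family of cells $a_i$ if
\begin{itemize}
\item for every $C$, the cell $b$ occurs in $C$ if and only if some $a_i$ does, and
\item $[b]=\bigcup_i[a_i]$.
\end{itemize}
This relation is transitive. Two cells are \emph{equivalent} if one reduces to the other. Conjugate cells are equivalent.

Say that $z$ is \emph{near} $x$ if $\fk_{z,0}\subseteq\fk_{x,0}$, or equivalently $U_x\subseteq U_z$. In this case $U_x$ acts on the cells at $z$. By Lemma \ref{support}(2),
\begin{equation}\label{refine}
(x,\gamma)\ \text{ reduces to the cells }\ (z,\gamma+Y),\quad Y\in\fk_{x,0}.
\end{equation}
For a cocharacter $\mu$ and small $\epsilon>0$, the point $z=x+\epsilon\mu$ is near $x$, and $\fk_{z,0}=\fk_{x,=0}^{\geq0}\oplus\fk_{x,0+}$. Here and below, superscripts refer to the weights of the cocharacter under discussion.

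We will bring every cell into the following normal form.

\begin{definition}
Let $\Gamma$ be polar at $x$, let $\lambda\in X_*(T)$ commute with the $\Gamma_i$, and let $n\in\fm_{x,=0}^{>0}$. Let $z=x-\epsilon\lambda$, with $\epsilon>0$ rational and small enough that $\fk_{z,0}=\fk_{x,=0}^{\leq0}\oplus\fk_{x,0+}$. A cell of the form $(z,\Gamma+n)$ is called \emph{terminal}.
\end{definition}

A terminal cell is contained in the polar cell $(x,\Gamma)$. If $n=0$, it is itself polar. Taking $\lambda=0$ shows that polar cells are terminal. The theorem follows from the next two propositions, which are proved in Sections \ref{pfreduction} and \ref{pfindependence}.

\begin{proposition}\label{reduction}
Every cell reduces to a family of terminal cells.
\end{proposition}

\begin{proposition}\label{independence}
Polar cells of the same type are equivalent.
\end{proposition}

\subsubsection{The first implication}

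We may assume $U\subseteq U_{x_0}$. Suppose $C^{U,\psi}\not\cong0$. By Lemma \ref{support}(2), some cell $b$ at $x_0$ contained in $\psi+\fu^\perp$ occurs in $C$. By Proposition \ref{reduction}, some terminal cell $a=(z,\Gamma+n)$ with $[a]\subseteq[b]$ occurs. By \eqref{refine}, the polar cell $(x,\Gamma)$ occurs, so $\irr(\Gamma)\in\Irr(C)$. The element $\Gamma+n$ has this type and is conjugate into $b$. This proves (1).

\subsubsection{The second implication}

\begin{lemma}\label{pure}
Suppose that a cell $b$ contains a pure element $\gamma$ and reduces to terminal cells $a_i$. Then some $a_i$ is a polar cell of type $\irr(\gamma)$.
\end{lemma}

\begin{proof}
Some conjugate of $\gamma$ lies in one of the $a_i$, say $(z,\Gamma+n)$. By Lemma \ref{split}(2) with $d=0$, it is conjugate to $\Gamma+X$ with $X\in\fm_{x,0}$, and the component of $X$ in $\fm_{x,=0}^{>0}$ is $n$. By (c), purity forces $X=0$. So $n=0$ and $\irr(\Gamma)=\irr(\gamma)$.
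\end{proof}

Now let $\gamma\in\psi+\fu^\perp$ be pure with $\irr(\gamma)\in\Irr(C)$, where again $U\subseteq U_{x_0}$. Reduce $(x_0,\gamma)$ to terminal cells. By the lemma, one of them is polar of type $\irr(\gamma)$. By Proposition \ref{independence}, that cell occurs in $C$. Hence $(x_0,\gamma)$ occurs, and Lemma \ref{support}(2) gives $\psi\in\Sigma_U(C)$. This proves (2).

\subsubsection{Standard subgroups}

Part (3) follows from (1), (2) and the first assertion of the next lemma.

\begin{lemma}\label{saturated}
Let $K$ be standard and $\tau\in\irr(\fk^\perp)$. Then $\fk^\perp$ contains a pure element of type $\tau$. Moreover, every element of $\fg((t))$ of type $\tau$ is conjugate into $\fk^\perp$.
\end{lemma}

\begin{proof}
We may assume that $K\subseteq U_{x_0}$ is normal in $I$. Then $\fk^\perp$ is $I$-stable and is a union of cells at $x_0$. Take $\gamma\in\fk^\perp$ of type $\tau$, and reduce $(x_0,\gamma)$ to terminal cells. Some conjugate of $\gamma$ lies in one of them, say $(z,\Gamma+n)$. Then $\irr(\Gamma)=\tau$, and $\Ad_g^{-1}(\Gamma+n)\in\fk^\perp$ for some $g$.

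Since $n$ has positive $\lambda$-weights, $n_a=\Ad_{\lambda(a)}n$ extends to $a\in\mathbb{A}^1$ with $n_0=0$. The locus
\[
\{(a,g'I)\in\mathbb{A}^1\times G((t))/I\ :\ \Ad_{g'}^{-1}(\Gamma+n_a)\in\fk^\perp\}
\]
is closed and contains $(a,\lambda(a)gI)$ for $a\neq0$. As $G((t))/I$ is ind-proper, it has a point over $a=0$. So the pure element $\Gamma$ is conjugate into $\fk^\perp$.

By Lemma \ref{pure}, there is now a polar cell $b$ of type $\tau$ with $[b]\subseteq G(F)\cdot\fk^\perp$. By Proposition \ref{reduction}, any element of type $\tau$ is conjugate into a terminal cell, hence into a polar cell of type $\tau$. By Proposition \ref{independence}, it lies in $[b]$.
\end{proof}

\subsubsection{Proof of Proposition \ref{reduction}}\label{pfreduction}

Call a cell \emph{adapted to $\Gamma$} if it is given as $(x,\Gamma+X)$, where $\Gamma$ is polar at $x$ and $X\in\fm$ has all its components in degrees $>-r_\Gamma$. Every cell is adapted to $0$. If $X\in\fm_{x,0}$, the cell is polar. Otherwise $X$ has a nonzero \emph{leading term} $v\in\fm_{x,=-s}$ of lowest degree, with $0<s<r_\Gamma$. We prove the following two claims, after conjugating all the data by $L_x$ as in (a).

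\begin{enumerate}
\item[(A)] If $v$ has nonzero semisimple part $v_{ss}$, then the cell reduces to cells adapted to $\Gamma+v_{ss}$.
\item[(B)] If $v$ is nilpotent, then the cell reduces to terminal cells and to cells adapted to $\Gamma$ whose leading term $v'$ has the following properties. Its degree lies in $(-s,0)$, and either $v'$ is not nilpotent or $\dim M\cdot\bar v'>\dim M\cdot\bar v$.
\end{enumerate}

These claims imply the proposition. Step (B) can be applied at most $\dim G$ times in a row. Each application of (A) adds a term to $\Gamma$, and the exponents $r_i$ are distinct, positive, and at most the initial value of $s$. By (b), there are only finitely many such exponents. So the process stops after a bounded number of steps.

\medskip\noindent\emph{Proof of (A).} Write $v=v_{ss}+v_n$. The element $\Gamma+v_{ss}$ is polar at $x$. Applying (a) to it, we get $h\in X_*(T)$ commuting with the $\Gamma_i$ and with $v_{ss}$, such that $[h,v_n]=2v_n$. (Take $h=0$ if $v_n=0$.) Let $z=x+\epsilon h$ with $\epsilon>0$ small and rational. Then $z$ is near $x$, and $v_n+\fk_{x,(-s)+}\subseteq\fk_{z,(-s)+}$. By \eqref{refine}, our cell reduces to cells $(z,\Gamma+v_{ss}+Y)$ with $Y\in\fk_{z,(-s)+}$. By Lemma \ref{split}(2), each is conjugate to a cell adapted to $\Gamma+v_{ss}$.

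\medskip\noindent\emph{Proof of (B).} Put $e=v$, and choose $(e,h,f)$ as in (a). Superscripts now denote $h$-weights. Consider the points $y_u=x+uh/2$ for rational $u\in[0,s]$. The $y_u$-degree of a space $\fg_\alpha t^i$ of weight $w$ is an affine function of $u$ with slope $w/2$. So $\Gamma$ is polar at $y_u$, and $e$ has $y_u$-degree $u-s$.

Call $u$ \emph{critical} if it is $0$ or $s$, or if some $\fg_\alpha t^i$ of weight $\neq0$ has $y_u$-degree $0$, or if some $\fg_\alpha t^i$ of weight $\neq2$ has $y_u$-degree $u-s$. There are finitely many critical values. For $u<s$, an \emph{$e$-cell at time $u$} is a cell
\[
(y_u,\Gamma+X),\qquad X\in e+\fm_{y_u,(u-s)+}.
\]
We start with an $e$-cell at time $0$. Let $u<u'$ be consecutive critical values. It suffices to reduce an $e$-cell at time $u$ to $e$-cells at time $u'$ and cells of the kinds allowed in (B).

Put $y=y_{u'}$ and $s'=s-u'$, and let $z=y_{u''}$ for a rational $u''\in(u,u')$. Then $z$ is near both $y_u$ and $y$, and
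\[
\fk_{z,0}=\fk_{y,=0}^{\leq0}\oplus\fk_{y,0+}.
\]
By \eqref{refine} and Lemma \ref{split}(1) at $y_u$, our cell reduces to cells $(z,\Gamma+X')$ with $X'\in X+\fm_{y_u,=0}$. As $u-s<0$, we still have $X'\in e+\fm_{y_u,(u-s)+}$.

Consider a component of $X'-e$ of weight $w$. The difference between its degree and that of $e$ is an affine function of time with slope $(w-2)/2$. This function is positive at $u$ and has no zero in $(u,u')$. So it is nonnegative at $u'$, and it vanishes there only if $w<2$. Therefore
\[
X'\in v'+\fm_{y,(-s')+}\qquad\text{for some }v'\in e+\fm_{y,=-s'}^{<2}.
\]
If $s'=0$, then $X'$ is congruent modulo $\fk_{z,0}$ to an element of $\fm_{y,=0}^{>0}$. So $(z,\Gamma+X')$ is terminal, with $\lambda=h$.

Suppose that $s'>0$, and put $\gamma=\Gamma+X'$. We claim that $(z,\gamma)$ is equivalent to $(y,\gamma)$. By \eqref{refine}, it is enough to show that each cell $(z,\gamma+Y)$ with $Y\in\fk_{y,0}$ is $U_y$-conjugate to $(z,\gamma)$. By Lemma \ref{split}(1), we may assume $Y\in\fm_{y,=0}$. For $Z\in\fm_{y,=s'}$ we have
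\[
\Ad_{\exp Z}(\gamma+Y)\equiv\gamma+Y+[Z,v']\pmod{\fk_{y,0+}}.
\]
So we need
\[
\fm_{y,=0}=[\fm_{y,=s'},v']+\fm_{y,=0}^{\leq0}.
\]
For $w>0$, the operator $\ad e$ maps $\fm^{w-2}_{y,=s'}$ onto $\fm^w_{y,=0}$, while $\ad(v'-e)$ maps it into weights less than $w$. The equality follows by induction on $w$, and the claim is proved.

The cell $(y,\gamma)$ is adapted to $\Gamma$, with leading term $v'$. For each $w\leq1$, we have
\[
\fm^w_{y,=-s'}=[e,\fm^{w-2}_{y,=0}]\oplus(\ker\ad f\cap\fm^w_{y,=-s'}).
\]
Conjugating by $\exp(\fm^{w-2}_{y,=0})$ for $w=1,0,-1,\dots$ in turn, we can therefore arrange that $v'\in e+\ker\ad f$. These conjugations fix $\Gamma$. If now $v'=e$, we have an $e$-cell at time $u'$. Otherwise $\bar v'$ is a point of the Slodowy slice at $\bar e$ in $\Lie M$, different from $\bar e$. This slice meets $M\cdot\bar e$ only in $\bar e$, and every nilpotent orbit meeting it has $\bar e$ in its closure \cite[Section 7.4]{Sl}. So either $\bar v'$ is not nilpotent, or its orbit has larger dimension than that of $\bar e$. This proves (B).\qed

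\subsubsection{Proof of Proposition \ref{independence}}\label{pfindependence}

We need the following lemma, which is proved in Section \ref{pfspringer}.

\begin{lemma}\label{springer}
Let $\Gamma$ be polar at $x$, and let $Q\subseteq H$ be a parabolic subgroup with unipotent radical $N_Q$. Put $U'=N_QU_x$. If $(x,\Gamma)$ occurs in $C$, then the restriction of $\Gamma$ to $\fu'$ lies in $\Sigma_{U'}(C)$.
\end{lemma}

\noindent\emph{Moving the point.} Let $\mu\in X_*(T)\otimes\mathbb{Q}$ commute with the $\Gamma_i$. We show that $(x,\Gamma)$ is equivalent to $(x+\mu,\Gamma)$. Along the segment from $x$ to $x+\mu$, the lattice $\fk_{z,0}$ changes only at finitely many rational points. So it suffices to compare $x$ with $z=x+\epsilon\mu$ for small $\epsilon>0$, for arbitrary $x$ and $\mu$. Let $Q\subseteq H$ be the parabolic subgroup with Lie algebra $\fm_{x,=0}^{\geq0}$.

We have $[(z,\Gamma)]\subseteq[(x,\Gamma)]$. Conversely, by Lemma \ref{split}, an element of $\Gamma+\fk_{x,0}$ is conjugate to $\Gamma+X$ with $X\in\fm_{x,0}$. After conjugating by $H$, the degree zero component of $X$ lies in $\Lie Q$. Then $X\in\fk_{z,0}$. So $[(z,\Gamma)]=[(x,\Gamma)]$.

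If $(z,\Gamma)$ occurs, then so does $(x,\Gamma)$, by \eqref{refine}. Suppose that $(x,\Gamma)$ occurs. We have $U'=N_QU_x\subseteq U_z$ and
\[
\fu'^\perp=\fm_{x,=0}^{\geq0}\oplus\fm^\perp_{x,=0}\oplus\fk_{x,0+}\subseteq\fm^\perp_{x,=0}+\fk_{z,0}.
\]
By Lemmas \ref{springer} and \ref{support}(2), some cell $(z,\Gamma+A)$ with $A\in\fm^\perp_{x,=0}$ occurs. By Lemma \ref{split}(1), it is $U_x$-conjugate to $(z,\Gamma)$.

\medskip\noindent\emph{The general case.} Let $(x,\Gamma)$ and $(x',\Gamma')$ be polar cells of the same type. Then they have the same exponents $r_i$, and there is $g\in G(\Omega)$ with $\Ad_g\bar\Gamma_i'=\bar\Gamma_i$ for all $i$. Both $\theta_x$ and $\theta'=g\theta_{x'}g^{-1}$ multiply $\bar\Gamma_i$ by $\zeta(-r_i)$. Hence $\theta'\in M\theta_x$.

A semisimple automorphism of $M$ preserves a pair consisting of a Borel subgroup and a maximal torus in it \cite[Theorem 7.5]{St}. After changing $g$ by an element of $M$, we may assume that $\theta_x$ and $\theta'$ preserve the same pair. Then $\theta'\in T_M\theta_x$, where $T_M$ is the torus of the pair. Let $S=(T_M^{\theta_x})^\circ$. The torus $T_M$ is the product of $S$ and the image of $a\mapsto a\theta_xa^{-1}\theta_x^{-1}$. So after changing $g$ by an element of $T_M$, we have $\theta'=\sigma\theta_x$ with $\sigma\in S$.

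The torus $S$ lies in $Z_G(\theta_x)^\circ$. Conjugating $\Gamma$ by an element of $L_x$, and changing $g$ accordingly, we may assume $S\subseteq T$. The element $\sigma$ has finite order, so $\sigma=\theta_\mu$ for some $\mu\in X_*(S)\otimes\mathbb{Q}$. This $\mu$ commutes with the $\Gamma_i$. By the first step we may replace $x$ by $x+\mu$, and then $g\theta_{x'}g^{-1}=\theta_x$.

This equality says that $t^{-x}gt^{x'}\in G(\overline F)$ is fixed by the Galois automorphism $t^q\mapsto\zeta(q)t^q$. So it lies in $G(F)$. It takes $x'$-degrees to $x$-degrees and $\Gamma'$ to $\Gamma$. The two cells are therefore conjugate.\qed

\subsubsection{Proof of Lemma \ref{springer}}\label{pfspringer}

Choose $R>0$ with $\Gamma\in\fk_{x,-R}$. Put $\bar U=U_x/K_{x,R+}$ and $\bar U'=N_Q\bar U$. The algebraic group $P=H\ltimes\bar U$ acts on $C^{K_{x,R+}}$. View $\Gamma$ as an element of $\fp^*$. It vanishes on $\Lie H$ and is fixed by $H$.

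Let $\cO\subseteq\bar\fu^*$ and $\cO'\subseteq\bar\fu'^*$ be the orbits of $\Gamma$ under $\bar U$ and $\bar U'$. Let $\cZ$ and $\cZ'$ be their preimages in $\fp^*$. The variety $\cZ$ is smooth, irreducible and $P$-stable. The variety $\cZ'$ is closed in $\cZ$ and is stable under the parabolic subgroup $Q\bar U$ of $P$. We obtain a proper map
\[
\pi:P\times^{Q\bar U}\cZ'\longrightarrow\cZ.
\]
It is surjective. Indeed, $\cZ=\bar U\cdot(\Gamma+(\Lie H)^*)$, and every element of $(\Lie H)^*$ is $H$-conjugate to one that vanishes on $\Lie N_Q$. By Lemma \ref{summand}, $\omega_\cZ$ is a direct summand of $\pi_*\omega$.

Let $\mathcal{N}\subseteq\fp$ be the closed subvariety of nilpotent elements. The exponential is a $P$-equivariant morphism $\mathcal{N}\to P$. Let $\mathcal{T}\subseteq D(\fp^*)$ consist of those $\mathcal{F}$ such that $\Phi(\mathcal{F})$ is supported on $\mathcal{N}$ and $\exp_*\Phi(\mathcal{F})$ acts by zero on $C^{K_{x,R+}}$. It is closed under cones and direct summands. The objects $\Phi(\omega_\cZ)$ and $\Phi(\omega_{\cZ'})$ are supported on $\bar\fu$ and $\bar\fu'$, and their exponentials are $E_\cO$ and $E_{\cO'}$. So we must show that $\omega_{\cZ'}\in\mathcal{T}$ implies $\omega_\cZ\in\mathcal{T}$.

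Each Bruhat cell of $H/Q$ lifts isomorphically to a subvariety $V\subseteq H$. Hence $\pi_*\omega$ has a finite filtration whose graded pieces are the objects $\mathrm{act}_*(\omega_V\boxtimes\omega_{\cZ'})$. The Fourier transform of such a piece is supported on $\mathcal{N}$. Its exponential is $\mathrm{conj}_*(\omega_V\boxtimes E_{\cO'})$, where $\mathrm{conj}(g,p)=gpg^{-1}$. This object is in the image of the continuous functor
\[
D(P\times P)\cong D(P)\otimes D(P)\to D(P),\qquad \mathcal{A}\boxtimes\mathcal{B}\mapsto\mathcal{A}*E_{\cO'}*\mathcal{B}.
\]
So it acts by zero if $E_{\cO'}$ does. In that case $\pi_*\omega$ lies in $\mathcal{T}$, and so does its summand $\omega_\cZ$.\qed

\medskip
This completes the proof of Theorem \ref{main}.

\section{Generators}

\subsection{Comparison of subgroups}

For a standard subgroup $K$, let $C_{K\gen}$ be the smallest full subcategory of $C$ that contains $C^K$ and is closed under colimits and the action of $D(G((t)))$. We say that $C$ is \emph{$K$-generated} if $C_{K\gen}=C$. We first treat the universal example.

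\begin{proposition}\label{universal}
For $K$ standard, $\Irr(D(G((t))/K))=\irr(\fk^\perp)$.
\end{proposition}

\begin{proof}
Put $C=D(G((t))/K)$. We claim that a cell $(x,\gamma)$ occurs in $C$ if and only if it meets $G(F)\cdot\fk^\perp$. The proposition follows, since every element of $\fk^\perp$ is conjugate into a polar cell by Proposition \ref{reduction}.

Choose a polarization $J\subseteq U_x$ at $\gamma$. Thus $J$ is open unipotent, $\gamma$ restricts to a character of $J$, and the codimension of $J$ in $U_x$ is half the dimension of the orbit of $\gamma$ in $\fu_x^*$. The $J$-orbit of $\gamma$ in $\fu_x^*$ is closed. It lies in the affine space $(\gamma+\fj^\perp)/\fk_{x,0}$ and has the same dimension. Hence
\[
\gamma+\fj^\perp=J\cdot(\gamma+\fk_{x,0}).
\]
By Lemma \ref{support}(2), the cell occurs if and only if $C^{J,\gamma}\not\cong0$.

This holds if and only if $\gamma$ vanishes on $\fj\cap\Ad_g\fk$ for some $g\in G(F)$. Indeed, for such a $g$, the $J$-orbit of $gK$ carries a nonzero $(J,\gamma)$-equivariant D-module, which we can push forward. Conversely, suppose $C^{J,\gamma}\not\cong 0$. Choose a nonzero object defined over a subfield of finite transcendence degree over $k$. By Lemma \ref{fibers}, it has a nonzero fiber at some $\Omega$-point $gK$. The character must then be trivial on the stabilizer of that point.

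Finally, $\gamma$ vanishes on $\fj\cap\Ad_g\fk$ if and only if $\gamma+\fj^\perp$ meets $\Ad_g\fk^\perp$. This proves the claim.
\end{proof}

\begin{corollary}\label{cut}
For every $G((t))$-category $C$ and every standard $K$,
\[
\Irr(C_{K\gen})=\Irr(C)\cap\irr(\fk^\perp),\qquad
\Irr(C/C_{K\gen})=\Irr(C)\setminus\irr(\fk^\perp).
\]
In particular, $C$ is $K$-generated if and only if $\Irr(C)\subseteq\irr(\fk^\perp)$.
\end{corollary}

\begin{proof}
Put $C'=C_{K\gen}$ and $C''=C/C'$. By \eqref{idem}, each $E_\cO$ is idempotent, so it kills $C$ if and only if it kills $C'$ and $C''$. Hence $\Irr(C)=\Irr(C')\cup\Irr(C'')$.

The category $C'$ is generated by the images of equivariant functors from $D(G((t))/K)$. So $\Irr(C')\subseteq\irr(\fk^\perp)$ by Proposition \ref{universal}. On the other hand $(C'')^K\cong0$, so $\Irr(C'')$ is disjoint from $\irr(\fk^\perp)$ by Theorem \ref{main}(3). This gives both formulas. The last statement holds because $C''\cong0$ exactly when $\Irr(C'')$ is empty.
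\end{proof}

\begin{corollary}\label{compare}
For standard subgroups $K$ and $K'$, the following are equivalent.
\begin{enumerate}
\item $C_{K\gen}\subseteq C_{K'\gen}$ for every $G((t))$-category $C$.
\item $\irr(\fk^\perp)\subseteq\irr(\fk'^\perp)$.
\item $\fk^\perp\subseteq G(F)\cdot\fk'^\perp$.
\end{enumerate}
\end{corollary}

\begin{proof}
If (2) holds, then $C_{K\gen}$ is $K'$-generated by Corollary \ref{cut}, which gives (1). If (1) holds, then $D(G((t))/K)$ is $K'$-generated, and (2) follows from Proposition \ref{universal} and Corollary \ref{cut}. The equivalence of (2) and (3) is Lemma \ref{saturated}.
\end{proof}

\subsection{A single generator}

By \cite[Definition 2.5 and Corollary 2.4]{Y1}, $C_{\leq r}$ is the subcategory generated by the $C_{K_{x,r+}\gen}$ for all $x$. Let $G((t))\text{-rep}_{\leq r}$ be the $2$-category of those $C$ with $C_{\leq r}=C$. Put
\[
K(r)=K_{r\check\rho,r+},\qquad\mathcal{H}_r=D(K(r)\backslash G((t))/K(r)).
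\]

\begin{theorem}\label{single}
Let $r\geq0$ be a real number.
\begin{enumerate}
\item For every $G((t))$-category $C$, we have $C_{\leq r}=C_{K(r)\gen}$. Its irregular types are the elements of $\Irr(C)$ of slope at most $r$.
\item The functor $C\mapsto C^{K(r)}$ is an equivalence from $G((t))\text{-}\mathrm{rep}_{\leq r}$ to the $2$-category of $\mathcal{H}_r$-module categories.
\item A point $x$ satisfies $C_{\leq r}=C_{K_{x,r+}\gen}$ for all $C$ if and only if every element of $\fg((t))$ of slope at most $r$ is conjugate into $\fk_{x,-r}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $(p_1,2\check\rho,p_{-1})$ be a principal $\mathfrak{sl}_2$-triple in $\fg$. Decompose $V=\ker\ad p_1$ into $\check\rho$-weight spaces $V_n$, $n\geq0$. By Kostant's theorem \cite{Ko}, the map $p_{-1}+V\to\fg/\!/G$ is an isomorphism, and linear functions on $V_n$ correspond to homogeneous invariants of degree $n+1$.

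Let $\gamma$ have slope at most $r$. Let $\gamma'=p_{-1}+\sum v_n$, with $v_n\in V_n((t))$, have the same image as $\gamma$ in $\fg/\!/G$. Then $\irr(\gamma')=\irr(\gamma)$, and $v_n$ has valuation at least $-r(n+1)$. So the components of $v_n$ have $r\check\rho$-degree at least $rn-r(n+1)=-r$. The element $p_{-1}$ has $r\check\rho$-degree $-r$. Hence $\gamma'\in\fk_{r\check\rho,-r}$.

Thus $\irr(\fk_{r\check\rho,-r})$ is the set of all irregular types of slope at most $r$. It contains $\irr(\fk_{x,-r})$ for every $x$. Now (1) follows from Corollaries \ref{compare} and \ref{cut}, and (3) follows from Corollary \ref{compare} and Lemma \ref{saturated}.

The functor in (2) has the left adjoint $\mathcal{M}\mapsto D(G((t))/K(r))\otimes_{\mathcal{H}_r}\mathcal{M}$, whose values are $K(r)$-generated. The unit is an equivalence, because taking $K(r)$-invariants commutes with colimits and tensor products. By \cite[Lemma 2.2 and Corollary 2.4]{Y1}, which rest on \cite{BGO}, the counit is fully faithful with image $C_{K(r)\gen}$. By (1), it is an equivalence when $C=C_{\leq r}$.
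\end{proof}

\begin{example}
If $r$ is an integer, every point $x$ works. Indeed, $\fk_{x,-r}=t^{-r}\fk_{x,0}$, and $G(F)\cdot\fk_{x,0}$ does not depend on $x$ by Lemma \ref{saturated}. For $r=0$ this recovers the theorem of \cite{RY} mentioned in the introduction.
\end{example}

\begin{example}
In general the choice of point matters. Let $G$ be almost simple with Coxeter number $h_G$, and let $r=1/h_G$. Suppose that $x\neq r\check\rho$ lies in the closed fundamental alcove. Then some simple affine root takes a value greater than $r$ at $x$. The affine roots with value $-r$ at $x$ are negative and do not involve this simple root. So $\fk_{x,=-r}$ consists of nilpotent elements, and $\fk_{x,-r}$ has no element of slope $r$. But $p_{-1}+t^{-1}e_{\max}$ has slope $r$, where $e_{\max}$ is a highest root vector. Hence $r\check\rho$ is the only point of the closed alcove that works.
\end{example}

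\subsection{Remarks and extensions}

\subsubsection{Relation to Yang's theorem}

Let $r>0$. The dual of $K_{x,r}/K_{x,r+}$ is $\fk_{x,=-r}$. Its unstable locus $\cY_{us}$ consists of the nilpotent elements \cite{Vi}. Let $\cY_\circ$ be the complement. The elements of $v+\fk_{x,(-r)+}$ have slope $r$ if $v\in\cY_\circ$, and slope less than $r$ if $v\in\cY_{us}$.

By Theorem \ref{single}, all irregular types of $C_{<r}$ have slope less than $r$, and none of those of $C/C_{<r}$ do. So Theorem \ref{main}(1) and Lemma \ref{support}(1) show that $E_{\cY_\circ}$ kills $C_{<r}$ and that $E_{\cY_{us}}$ kills $C/C_{<r}$. In other words, an object of $C^{K_{x,r+}}$ lies in $C_{<r}$ exactly when it is supported on $\cY_{us}$. For the right action of $G((t))$ on $D(G((t)))$, this is \cite[Theorem 3.2]{Y1}. (The left and right depth filtrations agree, as both are given by the same two-sided ideals.)

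Combining this with Theorem \ref{single} sharpens \cite[Corollary 3.4]{Y1}. In the notation of that paper, every nonzero $C$ purely of depth $r$ has $C^{K(r),\circ}\cong C^{K(r)}\not\cong0$. So the one category $D(G((t))/K(r))^\circ$ generates $G((t))\text{-rep}_{=r}$.

\subsubsection{Kac-Moody modules}

By \cite[Theorem 4.3]{Y1}, the depth $\leq r$ part of $\hat\fg_{\mathrm{crit}}\text{-mod}$ consists of the modules supported on the formal neighborhood of the opers of slope at most $r$. Theorem \ref{single} therefore gives a localization statement for every rational $r\geq0$:
\[
\hat\fg_{\mathrm{crit}}\text{-mod}_{\widehat{\mathrm{Op}^{\leq r}}}\cong D_{\mathrm{crit}}(G((t))/K(r))\otimes_{\mathcal{H}_r}\hat\fg_{\mathrm{crit}}\text{-mod}^{K(r)}.
\]
The integral case is the statement in \cite[Section 4.5.2]{Y1}. One expects the fiber of $\hat\fg_{\mathrm{crit}}\text{-mod}$ at an oper to have a single irregular type, matching that of the oper. We do not prove this. See \cite{Yi} for related results in the toral case.

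\subsubsection{Whittaker models}

Call an irregular type \emph{regular} if no root vanishes on it. Let $\Whit(C)$ be the category of $N((t))$-invariants of $C$ against the nondegenerate character $\psi$ given by pairing with $tp_{-1}$.

\begin{corollary}
If $\Irr(C)$ contains a regular irregular type, then $\Whit(C)\not\cong0$.
\end{corollary}

\begin{proof}
For $n\geq1$, let $\mathring I_n$ be the open unipotent subgroup with Lie algebra $\Ad_{t^{-n\check\rho}}(\mathfrak{n}[[t]]+t^n\mathfrak{b}^-[[t]])$. Pairing with $tp_{-1}$ defines a character $\psi$ of $\mathring I_n$. Raskin \cite[Section 2]{Ra1} proved that $C^{\mathring I_n,\psi}$ embeds fully faithfully in $\Whit(C)$.

Let $\Gamma$ be a polar element whose type is regular and lies in $\Irr(C)$. By Kostant's theorem, there is an element $tp_{-1}+v$, with $v\in V((t))$, having the same image as $\Gamma$ in $\fg/\!/G$. Since $\Gamma$ is regular semisimple, the two are conjugate over $\overline F$. So $tp_{-1}+v$ is pure of the same type. The element $v\in\mathfrak{b}((t))$ is orthogonal to $\mathfrak{n}((t))$, and for large $n$ it is orthogonal to $t^n\mathfrak{b}^-[[t]]$. For such $n$ it is orthogonal to $\Lie\mathring I_n$, and Theorem \ref{main}(2) gives $C^{\mathring I_n,\psi}\not\cong0$.
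\end{proof}

For $\mathrm{PGL}_2$, every nonzero irregular type is regular. So a nonzero $C$ has either a nonzero Whittaker model or nonzero $U_{x_0}$-invariants, a dichotomy due to Raskin \cite{Ra2}. The corollary extends it to all $G$, for categories whose irregular types are zero or regular.

\appendix

\section{Appendix}

We prove three standard facts about D-modules in the form used above. The first is the argument of Boyarchenko and Drinfeld \cite{BD}.

\begin{lemma}\label{convolution}
Let $U$ be a unipotent algebraic group, and let $\mathcal{F},\mathcal{G}\in D(\fu)$ be equivariant for the adjoint action. Then $\exp_*\mathcal{F}*\exp_*\mathcal{G}\cong\exp_*(\mathcal{F}*\mathcal{G})$, where the convolution on the right is additive.
\end{lemma}

\begin{proof}
There are Lie series $\phi_1,\phi_2$ in $X,Y$ with
\[
\log(e^Xe^Y)=e^{\ad\phi_1}X+e^{\ad\phi_2}Y.
\]
To construct them, suppose that the identity holds in degrees less than $n$, where $n\geq2$. The error in degree $n$ has the form $[a,X]+[b,Y]$. Add $a$ to $\phi_1$ and $b$ to $\phi_2$.

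The map $\Theta(X,Y)=(e^{\ad\phi_1}X,e^{\ad\phi_2}Y)$ is unitriangular with respect to the lower central series, so it is an automorphism of the variety $\fu\times\fu$. Equivariance gives $\Theta^!(\mathcal{F}\boxtimes\mathcal{G})\cong\mathcal{F}\boxtimes\mathcal{G}$, and hence the same for $\Theta_*$. In exponential coordinates, multiplication is $\Theta$ followed by addition.
\end{proof}

\begin{lemma}\label{fibers}
Let $k'\subseteq\Omega$ be an algebraically closed subfield of finite transcendence degree over $k$. Let $X$ be a variety over $k'$, let $C$ be a $k'$-linear category, and let $\mathcal{F}\in D(X)\otimes C$ be nonzero. Then the base change of $\mathcal{F}$ to $\Omega$ has nonzero $!$-fiber at some point of $X(\Omega)$.
\end{lemma}

\begin{proof}
By stratifying, we may assume that $X=\operatorname{Spec}A$ is smooth and affine. Then $\mathcal{F}$ has a nonzero underlying $A$-module in $C$. The residue fields $\kappa(\mathfrak{q})$ generate the derived category of $A$ under colimits \cite{Ne}. So $\mathcal{F}\otimes_A\kappa(\mathfrak{q})\neq0$ for some prime $\mathfrak{q}$. Choose an embedding $\kappa(\mathfrak{q})\to\Omega$ over $k'$. Then $\mathcal{F}\otimes_A\Omega\neq0$, and up to a shift this is the fiber at the corresponding point.
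\end{proof}

\begin{lemma}\label{summand}
Let $\pi:X\to Z$ be a proper surjection of varieties, with $Z$ smooth and irreducible. Then $\omega_Z$ is a direct summand of $\pi_*\omega_X$.
\end{lemma}

\begin{proof}
Choose a closed irreducible subvariety $X'\subseteq X$ that is generically finite over $Z$, of degree $d>0$. Since $Z$ is smooth, $\Hom(\omega_Z,\pi_*\omega_X)$ is the Borel-Moore homology group $H_{2\dim Z}^{BM}(X)$. The fundamental class of $X'$ thus gives a map $\omega_Z\to\pi_*\omega_X$. Its composite with the trace $\pi_*\omega_X\to\omega_Z$ is multiplication by $d$.
\end{proof}

\begin{thebibliography}{BGO}

\bibitem[BV]{BV} D.~Babbitt and V.~S.~Varadarajan, \emph{Formal reduction theory of meromorphic differential equations: a group theoretic view}, Pacific J. Math. 109 (1983).

\bibitem[BGO]{BGO} D.~Ben-Zvi, S.~Gunningham and H.~Orem, \emph{Highest weights for categorical representations}, Int. Math. Res. Not. (2020).

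\bibitem[Be]{Be} D.~Beraldo, \emph{Loop group actions on categories and Whittaker invariants}, Adv. Math. 322 (2017).

\bibitem[BD]{BD} M.~Boyarchenko and V.~Drinfeld, \emph{A motivated introduction to character sheaves and the orbit method for unipotent groups in positive characteristic}, arXiv:math/0609769.

\bibitem[CK]{CK} T.-H.~Chen and M.~Kamgarpour, \emph{Preservation of depth in the local geometric Langlands correspondence}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem[De]{De} S.~DeBacker, \emph{Homogeneity results for invariant distributions of a reductive $p$-adic group}, Ann. Sci. \'Ecole Norm. Sup. 35 (2002).

\bibitem[DF]{DF} G.~Dhillon and J.~F{\ae}rgeman, \emph{Singular support for $G$-categories}, arXiv:2410.18360.

\bibitem[Fi]{Fi} J.~Fintzen, \emph{Types for tame $p$-adic groups}, Ann. of Math. 193 (2021).

\bibitem[FZ]{FZ} E.~Frenkel and X.~Zhu, \emph{Any flat bundle on a punctured disc has an oper structure}, Math. Res. Lett. 17 (2010).

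\bibitem[GGS]{GGS} R.~Gomez, D.~Gourevitch and S.~Sahi, \emph{Generalized and degenerate Whittaker models}, Compos. Math. 153 (2017).

\bibitem[KM]{KM} J.-L.~Kim and F.~Murnaghan, \emph{Character expansions and unrefined minimal $K$-types}, Amer. J. Math. 125 (2003).

\bibitem[Ko]{Ko} B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963).

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Characteristic varieties of character sheaves}, Invent. Math. 93 (1988).

\bibitem[MP]{MP} A.~Moy and G.~Prasad, \emph{Unrefined minimal $K$-types for $p$-adic groups}, Invent. Math. 116 (1994).

\bibitem[Ne]{Ne} A.~Neeman, \emph{The chromatic tower for $D(R)$}, Topology 31 (1992).

\bibitem[Ra1]{Ra1} S.~Raskin, \emph{$\mathcal{W}$-algebras and Whittaker categories}, Selecta Math. 27 (2021).

\bibitem[Ra2]{Ra2} S.~Raskin, \emph{Affine Beilinson-Bernstein localization at the critical level for $\mathrm{GL}_2$}, Ann. of Math. 195 (2022).

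\bibitem[RY]{RY} S.~Raskin and D.~Yang, \emph{Affine Beilinson-Bernstein localization at the critical level}, arXiv:2203.13885.

\bibitem[Sl]{Sl} P.~Slodowy, \emph{Simple singularities and simple algebraic groups}, Lecture Notes in Math. 815, Springer, 1980.

\bibitem[St]{St} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. 80 (1968).

\bibitem[Vi]{Vi} E.~B.~Vinberg, \emph{The Weyl group of a graded Lie algebra}, Izv. Akad. Nauk SSSR Ser. Mat. 40 (1976).

\bibitem[Y1]{Y1} D.~Yang, \emph{Categorical Moy-Prasad theory}, arXiv:2104.12917.

\bibitem[Y2]{Y2} D.~Yang, \emph{On Moy-Prasad quotients over Laurent series fields}, arXiv:2603.12623.

\bibitem[Yi]{Yi} L.~Yi, \emph{An explicit local geometric Langlands for supercuspidal representations: the toral case}, arXiv:2506.13179.

\end{thebibliography}

\end{document}
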